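\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,paralist,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\x}{\mathbf x}
\newcommand{\m}{\mathsf m}
\newcommand{\dd}{\mathrm d}
\newcommand{\vol}{\operatorname{vol}}

\title[The defect in Ruelle's inequality]{The defect in Ruelle's inequality and SRB measures for stochastic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

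\begin{abstract}
For a random dynamical system driven by white noise on a separable Hilbert space, we prove under logarithmic integrability that every invariant measure $\nu$ satisfies $h_\nu+a_\nu\le\chi^+_\nu$. Here $h_\nu$ is the metric entropy, $\chi_\nu^+$ is the sum of the positive Lyapunov exponents, and $a_\nu$ is the information per unit time that the present state and the past noise carry about the future noise. Hence every SRB measure is Markovian, with no ellipticity or ergodicity assumption. If the noise is non-degenerate in the sense of H\"ormander or Malliavin, then equality holds for every invariant measure. As an application, for the two-dimensional Navier--Stokes equation with as few as four forced modes, the Markovian measure is the one and only invariant measure satisfying the entropy formula. It is the unique SRB measure if it has a positive exponent, and otherwise there is no SRB measure.
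\end{abstract}
\maketitle

\section{Introduction}

An SRB measure is an invariant measure with a positive Lyapunov exponent whose conditional measures along unstable manifolds have densities. For diffeomorphisms of closed manifolds these measures are detected by entropy. Ruelle's inequality \cite{Ru78} bounds the metric entropy by the sum of the positive exponents. Smooth measures attain the bound \cite{Pes}, and when there are positive exponents, equality (the \emph{entropy formula}) is equivalent to the SRB property \cite{LS,LY85}.

For compositions of independent random diffeomorphisms, the Markovian measure attached to a stationary density satisfies the entropy formula \cite{LY88,LQ,Bis}. A random system may have many other invariant measures, which anticipate the noise. Lian and Zhang \cite{LZ} recently considered the equation
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+\sum_{i=1}^m\sigma_i(X_t)\,dW^i_t
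\end{equation}
on $\R^d$ under the following hypotheses:
\begin{enumerate}[(H1)]
\item $b$ is smooth and $\sigma_i\in C_b^\infty$;
\item $\langle x,b(x)\rangle\le-\alpha|x|^p+\beta$ and $|b|+|\nabla b|+|\nabla^2b|\le C(1+|x|^p)$ for some $\alpha,\beta,C>0$ and $p>2$;
\item $\sum_i\sigma_i\sigma_i^T$ is uniformly elliptic.
\end{enumerate}
They proved that the Markovian measure is the only invariant measure satisfying the entropy formula. Their proof rests on exponential ergodicity and on the spectral theory of Feynman--Kac operators.

It is natural to ask how much of this depends on the mixing properties of the diffusion, by how much the other invariant measures miss the entropy formula, and what happens for stochastic PDE. We show that no property of the diffusion is needed to exclude anticipating measures. We compute the defect exactly for non-degenerate noise. Both results hold in infinite dimensions.

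\subsection{Invariant measures}
Let $(\Omega,\F,\mathbb P,(\theta_t))$ be the two-sided Wiener shift in $\R^m$, and let $\F_s^t$ be generated by the increments on $[s,t]$. The paths $\omega_j:=(\omega(j+t)-\omega(j))_{0\le t\le1}$, $j\in\Z$, are independent elements of $\mathcal W:=C_0([0,1];\R^m)$ with Wiener law $\mathbf p$. We write $\omega_i^j=(\omega_i,\dots,\omega_j)$, and likewise for other sequences.

Throughout, $\varphi$ is a random dynamical system (RDS) over this shift on a separable Hilbert space $(\X,|\cdot|)$ of finite or infinite dimension. We assume that $\varphi(1,\omega)=f_{\omega_0}$ for a Borel map $(w,x)\mapsto f_w(x)$. We also assume that, for $\mathbf p$-a.e.\ $w$, the map $f_w$ is $C^2$ and injective, and its derivative at every point is injective and compact.

A probability measure $\nu$ on $\Omega\times\X$ is \emph{invariant} if its first marginal is $\mathbb P$ and it is preserved by the maps $\Phi_t(\omega,x)=(\theta_t\omega,\varphi(t,\omega)x)$. The proofs in Sections \ref{s2}--\ref{s5} use only invariance under $\Phi:=\Phi_1$, and ergodicity always refers to $\Phi$. Being injective, $\Phi$ is invertible modulo $\nu$. For $\x=(\omega,x)$ and $j\in\Z$, let $X_j(\x)$ be the $\X$-coordinate of $\Phi^j\x$.

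The measure $\nu$ is \emph{Markovian} if its sample measures $\nu_\omega$ are $\F^0_{-\infty}$-measurable. Markovian measures correspond bijectively to stationary measures of the Markov semigroup \cite[Theorem 1.7.2]{A}. Put $\G:=\F_{-\infty}^0\otimes\mathscr B(\X)$.

\begin{definition}
The \emph{anticipation} of $\nu$ is the mutual information under $\nu$
\[
a_\nu(\varphi):=I(\G;\omega_0)=\int D\big(\nu(\omega_0\in\cdot\mid\G)\,\big\|\,\mathbf p\big)\,d\nu\in[0,\infty],
\]
where $D$ denotes relative entropy.
\end{definition}

It vanishes exactly when $\nu$ is Markovian (Lemma \ref{ant}).

\subsection{Metric entropy and SRB measures}
The metric entropy is
\[
h_\nu(\varphi):=\sup_\alpha\lim_{n\to\infty}\frac1nH\big(\alpha(X_0),\dots,\alpha(X_{n-1})\mid\F\big),
\]
where $\alpha$ runs over the finite Borel partitions of $\X$. Let $A^n(\x):=\dd_x\varphi(n,\omega)$ and $A:=A^1$. Let $s_1\ge s_2\ge\cdots$ denote the singular values of an operator, with $s_i=0$ for $i>\dim\X$.

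\begin{definition}
An invariant measure $\nu$ is \emph{log-integrable} if:
\begin{enumerate}[(I1)]
\item there is $G\ge1$ with $\log G\in L^1(\nu)$ such that $\|\dd_yf_{\omega_0}\|+\|\dd^2_yf_{\omega_0}\|\le G(\x)$ whenever $|y-x|\le1/G(\x)$;
\item $\Psi_t(A):=\sum_i\log^+(t\,s_i(A))$ belongs to $L^1(\nu)$ for every $t>0$.
\end{enumerate}
\end{definition}

In finite dimension (I2) follows from (I1). Some condition of this kind is needed on non-compact spaces even for Ruelle's inequality; see the discussion in \cite{LZ2}. By Kingman's theorem the Lyapunov exponents $\chi^i_\nu:=\lim\frac1n\log s_i(A^n)$ exist almost everywhere. We put
\[
\chi_\nu^+:=\int\sum_i(\chi_\nu^i)^+\,d\nu,\qquad k:=\#\{i:\chi^i_\nu>0\}.
\]
The \emph{entropy formula} is the equality $h_\nu(\varphi)=\chi^+_\nu$.

The unstable manifold $W^u(\x)$ consists of the points $y$ having a backward orbit $(y_{-n})$ along $\omega$ with $\limsup\frac1n\log|y_{-n}-X_{-n}|<0$. A measurable partition $\eta$ of $\{k\ge1\}$ is \emph{subordinate} to $W^u$ if, for a.e.\ $\x$, the atom $\eta(\x)$ lies in $\{\omega\}\times W^u(\x)$ and contains a neighbourhood of $\x$ in this manifold. Such partitions are provided by the construction of \cite{LS}; see \cite{LiShu,BY} for infinite dimensions.

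\begin{definition}
A log-integrable measure $\nu$ is an \emph{SRB measure} if $\chi_\nu^+>0$ and, for every subordinate partition $\eta$, the conditional measures $\nu_\x^\eta$ are absolutely continuous with respect to volume on $W^u(\x)$.
\end{definition}

\subsection{Main results}
We call the noise \emph{non-degenerate} if one of the following holds:
\begin{enumerate}[(N1)]
\item $\dim\X<\infty$, and for every $x$ the law of $f_w(x)$ under $\mathbf p$ has a density.
\item For every $x$ the map $w\mapsto f_w(x)$ is $C^1$ on $\mathcal W$. There is a Borel set $\X_0$, containing $f_w(\X)$ for a.e.\ $w$, such that for each $x\in\X_0$ the derivative of this map has dense range for $\mathbf p$-a.e.\ $w$.
\end{enumerate}

\begin{thm}\label{main}
Let $\nu$ be a log-integrable invariant measure.
\begin{enumerate}[\rm(a)]
\item With no assumption on the noise, $h_\nu(\varphi)+a_\nu(\varphi)\le\chi^+_\nu<\infty$.
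\item If the noise is non-degenerate, then
\begin{equation}\label{id}
h_\nu(\varphi)+a_\nu(\varphi)=\chi_\nu^+.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{srb}
Let $\nu$ be a log-integrable invariant measure.
\begin{enumerate}[\rm(a)]
\item If $\nu$ is SRB, then it satisfies the entropy formula. If it satisfies the entropy formula, then it is Markovian.
\item Let the noise be non-degenerate and let $\nu$ be Markovian. Then $\nu$ satisfies the entropy formula, and it is SRB if $\chi_\nu^+>0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{corsde}
Assume that \eqref{sde} satisfies {\rm(H1)} and {\rm(H2)}.
\begin{enumerate}[\rm(a)]
\item Every invariant measure satisfying the entropy formula, and in particular every SRB measure, is Markovian. So there is at most one such measure if the stationary measure is unique.
\item If the parabolic H\"ormander condition holds, for instance under {\rm(H3)}, then \eqref{id} holds for every invariant measure. The measures satisfying the entropy formula are then exactly the Markovian ones.
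\end{enumerate}
\end{cor}

Under (H3) the stationary measure is unique, so (b) contains the theorem of \cite{LZ}.

Next consider the Navier--Stokes equation on $\mathbb T^2$ with viscosity $\varepsilon>0$,
\begin{equation}\label{nse}
du+\big((u\cdot\nabla)u-\varepsilon\Delta u+\nabla\pi\big)\,dt=\sum_{j\in\mathcal K}q_j\,dW^j,\qquad\operatorname{div}u=0,
\end{equation}
on the space $\X$ of mean-zero divergence-free $L^2$ fields. Here $\mathcal K=-\mathcal K$ is a finite subset of $\Z^2\setminus\{0\}$. For each pair $\pm j$, the fields $q_{\pm j}\in\X$ have vorticities $\sin(j\cdot x)$ and $\cos(j\cdot x)$. Assume that $\mathcal K$ generates $\Z^2$ and contains two vectors of different lengths; an example is $\{\pm(1,0),\pm(1,1)\}$. Then the stationary measure is unique \cite[Theorem 2.1]{HM}. Let $\mu$ be its Markovian measure.

\begin{thm}\label{ns}
For every $\varepsilon>0$, each invariant measure of \eqref{nse} is log-integrable and satisfies \eqref{id}. The measure $\mu$ satisfies the entropy formula, and no other invariant measure does. If $\chi^+_\mu>0$, then $\mu$ is the unique SRB measure. If $\chi_\mu^+=0$, then there is no SRB measure.
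\end{thm}

\begin{remark}
For $dX=X\,dt+dW$, the invariant measure carried by $X_0=-\int_0^\infty e^{-t}\,dW_t$ has $h_\nu=0$ and $a_\nu=\chi_\nu^+=1$. Non-degeneracy cannot be dropped from Theorem \ref{main}(b). Indeed, $dX=(X-X^3)\,dt+\sin X\,dW$ satisfies (H1) and (H2), and $\nu=\mathbb P\otimes\delta_0$ has $h_\nu=a_\nu=0$ and $\chi^+_\nu=1/2$. We do not characterise equality for degenerate noise, and we do not decide whether $\chi^+_\mu>0$ for \eqref{nse}.
\end{remark}

We now compare these results with earlier work.

\textbf{The inequality.} Up to time reversal, $a_\nu$ is a Furstenberg entropy. The invariance principle \cite{Led,Cr,AV} bounds it by the dimension times an extremal exponent. It therefore shows that $\nu$ is Markovian when no exponent is positive. Brown and Rodriguez Hertz \cite{BRH} recently obtained a Ledrappier--Young formula for Furstenberg entropy, in which the metric entropy appears as it does here. They treat $C^{1+\beta}$ diffeomorphisms of closed manifolds with discrete noise of finite entropy, which excludes Brownian noise. In the setting (H1)--(H3), the proof in \cite{LZ} bounds $\chi_\nu^+-h_\nu$ from below by a Legendre transform of a Feynman--Kac pressure.

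\textbf{The identity and the SRB property.} For Markovian measures in finite dimension these are the results of \cite{LY88,LQ,Bis}. In infinite dimensions, Ruelle's inequality is due to Thieullen \cite{Th}, and the relation between the entropy formula and the SRB property was studied in \cite{LiShu,BY}. We know of no earlier proof of \eqref{id} for anticipating measures of a stochastic flow, or of the entropy formula for \eqref{nse}.

\textbf{The methods.} Tracking an orbit by a finite-rate code is a standard device in state estimation \cite{KY}, and our use of the chain rule is that of directed information \cite{Mas}. The lower bound adapts Ma\~n\'e's proof of Pesin's formula \cite{Ma}. The SRB property is obtained by pushing discs forward, as in \cite{PS}. In infinite dimensions the discs are produced by the noise itself.

Section \ref{s2} collects the facts on Lyapunov exponents that we need. In Section \ref{s3} we construct the code and prove Theorem \ref{main}(a). Sections \ref{s4} and \ref{s5} prove Theorem \ref{main}(b) and Theorem \ref{srb}. The applications are in Section \ref{s6}.

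\section{Multiplicative ergodic theorem and unstable cones}\label{s2}

In this section $\nu$ is log-integrable, and $\Psi:=\Psi_{128}$. A positive function $Q$ is \emph{tempered} if $\frac1n\log Q\circ\Phi^n\to0$ a.e.\ as $n\to\pm\infty$. By Birkhoff's theorem $G$ is tempered.

\begin{lemma}\label{power}
Conditions {\rm(I1)} and {\rm(I2)} hold for the time-$N$ map, for every $N\ge1$. Moreover $k<\infty$ a.e., $\chi_\nu^+<\infty$, and $\frac1N\int\Psi(A^N)\,d\nu\to\chi_\nu^+$.
\end{lemma}

\begin{proof}
Let $P=\prod_{j<N}G\circ\Phi^j$. If $|y-x|\le1/P$, then by induction the $j$-th iterate of $y$ is within $1/G(\Phi^j\x)$ of $X_j$ for $j<N$. So the first two derivatives of the time-$N$ map at $y$ are bounded by $P$ and $NP^2$, which gives (I1). Since $\Psi_t(A)=\log\max_{i\ge0}t^i\|\wedge^iA\|$, we have
\begin{equation}\label{sub}
\Psi_{t^N}(A^N)\le\sum_{j<N}\Psi_t(A\circ\Phi^j).
\end{equation}
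This gives (I2).

Taking $t=e$ in \eqref{sub}, dividing by $N$ and using Fatou's lemma, we find that $\sum_i(\chi^i_\nu+1)^+$ is integrable. In particular a.e.\ point has a negative exponent. Hence, for large $N$, only a fixed finite number of terms of $\Psi(A^N)$ are non-zero, and $\frac1N\Psi(A^N)\to\sum_i(\chi^i_\nu)^+$ a.e. This sequence is uniformly integrable by \eqref{sub}.
\end{proof}

For the rest of the section, $\nu$ is ergodic with $k\ge1$, and we fix $0<\lambda<\chi_\nu^k/4$. We use the multiplicative ergodic theorem and the unstable manifold theorem in the following form.

\begin{thm}[\cite{Ru82,LL}]\label{met}
The following hold on an invariant Borel set $\Gamma$ of full measure.
\begin{enumerate}[\rm(I)]
\item There is a measurable splitting $\X=E^u(\x)\oplus E^{cs}(\x)$, written $v=v^u+v^{cs}$, with tempered projections. It satisfies $\dim E^u=k$, $AE^u=E^u\circ\Phi$ and $AE^{cs}\subset E^{cs}\circ\Phi$.
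\item We have $\limsup\frac1n\log\|A^n|_{E^{cs}}\|\le0$ and $\frac1n\log\|A^{-n}|_{E^u}\|\to-\chi_\nu^k$. The Jacobian $J_n:=|\det A^n|_{E^u}|$ satisfies $\frac1n\log J_n\to\chi_\nu^+$.
\item $W^u(\x)$ is an injectively immersed $C^1$ manifold, tangent to $E^u(\x)$ at $x$. There are a measurable $M_0\ge1$ and $C^1$ maps $y^\x:\{u\in E^u(\x):|u|<1/M_0\}\to W^u(\x)$, measurable in $\x$, with $(y^\x(u)-x)^u=u$. Their backward orbits satisfy $|y^\x_{-j}(u)-X_{-j}|\le M_0|u|e^{-3\lambda j}$ for $j\ge0$.
\end{enumerate}
\end{thm}

Define the Lyapunov norm by $\|v\|_\x:=\max\{\|v^u\|_\x,\|v^{cs}\|_\x\}$, where
\[
\|v^u\|_\x:=\sup_{n\ge0}e^{4\lambda n}|A^{-n}v^u|,\qquad\|v^{cs}\|_\x:=\sup_{n\ge0}e^{-\lambda n}|A^nv^{cs}|.
\]
In these norms $A$ expands $E^u$ by at least $e^{4\lambda}$ and expands $E^{cs}$ by at most $e^{\lambda}$. There is a tempered $L\ge1$ with
\begin{equation}\label{norms}
\tfrac12|v|\le\|v\|_\x\le L(\x)|v|,\qquad|v^u|\le\|v\|_\x.
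\end{equation}
To see that $L$ can be taken tempered, let $L'$ be the supremum of $\|v\|_\x/|v|$ over either one of the two subspaces. Then $L'\le\max\{1,\|A\|\}\,L'\circ\Phi$. So Birkhoff's theorem applies to $\log L'-\log L'\circ\Phi$, and $\frac1n\log L'\circ\Phi^n$ has an a.e.\ limit as $n\to\pm\infty$. This limit is zero because the sequence tends to zero in probability.

Let $\mathcal C(\x):=\{v:\|v^{cs}\|_\x\le\|v^u\|_\x\}$. A $C^1$ map $\psi$ from an open ball $O\subset\R^k$ to $\X$ is an \emph{$M$-disc at $\x$} if
\[
v\in\mathcal C(\x)\quad\text{and}\quad M^{-1}|e|\le|v^u|\le M|e|
\]
for all pairs $(e,\,v=\dd_\xi\psi\,e)$ and all pairs $(e=\xi-\xi',\,v=\psi(\xi)-\psi(\xi'))$. If $\dd_{\xi_0}\psi$ maps $\R^k\setminus\{0\}$ into the interior of $\mathcal C(\x)$, then $\psi$ is an $M$-disc near $\xi_0$ for some $M$.

Put $Q:=2G\cdot L\circ\Phi$, which is tempered. Fix $\kappa_*\in(0,\frac12)$ with $e^{4\lambda}-\kappa_*\ge e^{3\lambda}$ and $e^\lambda+\kappa_*\le e^{2\lambda}$. We abbreviate $y_j=\varphi(j,\omega)y$ and $\|\cdot\|_j=\|\cdot\|_{\Phi^j\x}$.

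\begin{lemma}\label{cone}
Let $\x\in\Gamma$, and let $r_0,\dots,r_{n-1}>0$ satisfy $\kappa_j:=Q(\Phi^j\x)r_j\le\kappa_*$. Put $\mathcal B:=\{y:|y_j-X_j|<r_j\text{ for }0\le j<n\}$. For an $M$-disc $\psi$ at $\x$, put $S:=\psi^{-1}\mathcal B$ and $\Theta(\xi):=(\psi(\xi)_n-X_n)^u$.
\begin{enumerate}[\rm(a)]
\item For $\xi,\xi'\in S$ and $0\le j\le n$, we have $\|\psi(\xi)_j-\psi(\xi')_j\|_j\le e^{-3\lambda(n-j)}\|\Theta(\xi)-\Theta(\xi')\|_n$. In particular $\Theta$ is injective on $S$.
\item On $S$, we have $M^{-k}\prod_j(1-\kappa_j)^k\le|\det\dd\Theta|/J_n(\x)\le M^k\prod_j(1+\kappa_j)^k$.
\item If $y,y'\in\mathcal B$ and $(y_n-y_n')^u=0$, then $\|y_n-y'_n\|_n\le e^{2\lambda n}\|y-y'\|_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the difference of two orbits starting in $\mathcal B$, or a tangent vector along one such orbit. By (I1), the mean value theorem and \eqref{norms}, it evolves by
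\[
v_{j+1}=A(\Phi^j\x)v_j+R_jv_j,\qquad\|R_jv\|_{j+1}\le\kappa_j\|v\|_j.
\]
Hence $\|v^{cs}_{j+1}\|_{j+1}\le e^{2\lambda}\|v_j\|_j$. If $v_j$ is in the cone, then $\|v^u_{j+1}\|_{j+1}\ge e^{3\lambda}\|v_j\|_j$, so $v_{j+1}$ is in the cone too. This proves (a).

The tangent planes of the iterated disc lie in the cones, so they are graphs over $E^u$. In the coordinate $v^u$, the $j$-th step is $A(\Phi^j\x)(\mathrm{Id}+R_j')$ with $\|R'_j\|_j\le\kappa_j$. The eigenvalues of $R_j'$ have modulus at most $\kappa_j$, and (b) follows.

In (c), if the difference lies in the cone at some time, then it does so at time $n$, where it must vanish. Otherwise its norm equals that of its $E^{cs}$-component at all times, and it grows by at most $e^{2\lambda}$ per step.
\end{proof}

\section{Coding of orbits and the upper bound}\label{s3}

We use the standard properties of mutual information: the chain rule, continuity along increasing $\sigma$-algebras, and Fano's inequality \cite{Gr}. We also use the joint weak lower semicontinuity of $D$ on Polish spaces, and the inequality
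\begin{equation}\label{dv}
\int\log F\,d\pi\le D(\pi\|\pi_0)+\log\int F\,d\pi_0\qquad(F\ge1);
\end{equation}
see \cite[Section 1.4]{DE}.

Let $Y_j=Y_0\circ\Phi^j$ be a countable-valued process with $H(Y_0)<\infty$, and put $h(Y):=\lim\frac1nH(Y_0^{n-1}\mid\F)$. For two such processes, relative entropy theory \cite[Chapter 0]{LQ} gives
\begin{equation}\label{rel}
h(Y')\le h(Y)+H\big(Y_0'\mid\F\vee\sigma(Y_j:j\in\Z)\big),\qquad h(Y)\le h_\nu(\varphi).
\end{equation}
It also shows that $h_\nu$ is affine under the ergodic decomposition, and that the time-$N$ map has entropy $Nh_\nu$. Moreover,
\begin{equation}\label{window}
\limsup_{n\to\infty}\frac1nH(Y_0^n\mid\omega_0^{n-1})\le h(Y).
\end{equation}
Indeed, cutting $Y_0^n$ into blocks of length $N$ bounds the left side by $\frac1NH(Y_0^{N-1}\mid\omega_{-l}^{N+l})$ for each $l$. Now let $l\to\infty$ and then $N\to\infty$.

Since $\mathbb P$ is ergodic, almost every ergodic component $\nu^\x$ of $\nu$ has marginal $\mathbb P$. It is log-integrable if $\nu$ is.

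\begin{lemma}\label{ant}
\begin{enumerate}[\rm(a)]
\item $I(\G;\omega_0^{n-1})=n\,a_\nu(\varphi)$ for all $n\ge1$.
\item $a_\nu(\varphi)=0$ if and only if $\nu$ is Markovian.
\item $a_\nu(\varphi)=\int a_{\nu^\x}(\varphi)\,d\nu(\x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By injectivity, $\Phi^{-j}\G=\G\vee\sigma(\omega_0^{j-1})$ modulo $\nu$. The chain rule and the independence of the $\omega_j$ give
\[
I(\G;\omega_0^{n-1})=\sum_{j<n}I(\Phi^{-j}\G;\omega_j)=n\,a_\nu(\varphi).
\]
Thus $a_\nu(\varphi)=0$ if and only if $\G$ is independent of $\F_0^\infty$. This says that the law of $X_0$ given $\F$ equals its law given $\F^0_{-\infty}$, which proves (b).

The $\sigma$-algebras $\Phi^{-j}\G$ increase to the full one. For an invariant set $B$, the norm $\|\mathbf 1_B-\E_\nu[\mathbf 1_B\mid\Phi^{-j}\G]\|_{L^1}$ is independent of $j$ and tends to zero. So $B\in\G$ modulo $\nu$. The conditional law of $\omega_0$ given $\G$ is therefore the same for $\nu$ and for almost every component, which gives (c).
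\end{proof}

\begin{lemma}\label{pack}
Let $\varrho\le1/(64G(\x))$. A subset of $f_{\omega_0}(\overline B(x,2\varrho))$ whose points are more than $\varrho/4$ apart has at most $e^{\Psi(A(\x))}$ elements.
\end{lemma}

\begin{proof}
On this ball $f_{\omega_0}$ differs from its linearisation by at most $2G\varrho^2\le\varrho/32$. After rescaling, we obtain equally many points of $A(\overline B(0,1))$ that are more than $1/16$ apart. Let $i$ be the number of singular values exceeding $1/64$. Project orthogonally onto the span of the corresponding axes. We get points more than $1/32$ apart in the $i$-dimensional ellipsoid $\mathcal E$ with semi-axes $s_1,\dots,s_i$. The balls of radius $1/64$ around them are disjoint and lie in $2\mathcal E$. So their number is at most $\prod_{j\le i}128s_j$.
\end{proof}

The next proposition provides a stationary code that lets an observer who knows the noise follow the orbit. The size of the code does not depend on the precision.

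\begin{proposition}\label{code}
Let $\nu$ be ergodic and log-integrable, and let $r>0$ be tempered. There are stationary processes $Y_j$, $\hat X_j\in\X$ and $\varrho_j>0$ on $(\Omega\times\X,\nu,\Phi)$, where $Y_j$ takes countably many values, including a symbol $*$ of positive probability, such that almost surely:
\begin{enumerate}[\rm(a)]
\item $|\hat X_j-X_j|\le\varrho_j\le\frac14\,r\circ\Phi^j$;
\item if $Y_i=*$ and $j\ge i$, then $(\hat X_j,\varrho_j)$ is a fixed Borel function of $(Y_i^j,\omega_i^{j-1})$.
\end{enumerate}
Moreover, for every $p>1$,
\[
H(Y_0)\le p\int\Psi(A)\,d\nu+c_p,\qquad c_p:=\log\Big(1+3\sum_{n\ge1}n^{-p}\Big).
\]
\end{proposition}

\begin{proof}
Let $g:=\lceil\log_2\max\{4/r,64G\}\rceil$ and $\ell_0:=\sup_{j\in\Z}(g\circ\Phi^j-|j|)$. By temperedness $\ell_0$ is finite a.e. Put $\ell_j=\ell_0\circ\Phi^j$ and $\varrho_j=2^{-\ell_j}$. Then $|\ell_{j+1}-\ell_j|\le1$ and $\varrho_0\le\min\{r/4,1/(64G)\}$.

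Fix a dense sequence $(z_i)$ in $\X$. Given $(w,\hat x,\varrho)$, go through the points $f_w(z_i)$ with $z_i\in\overline B(\hat x,\varrho)$ in order. Keep a point if it is more than $\varrho/4$ away from all points kept before. This produces a list $c_1,c_2,\dots$ depending in a Borel way on $(w,\hat x,\varrho)$.

Suppose that $|\hat x-X_j|\le\varrho_j$. By Lemma \ref{pack}, the list of $(\omega_j,\hat x,\varrho_j)$ has at most $\exp\Psi(A\circ\Phi^j)$ terms. By continuity, one of them is within $\varrho_j/4\le\varrho_{j+1}$ of $X_{j+1}$.

Choose $l\in\Z$ and $q\in\X$ such that $B:=\{\ell_0=l,\ |X_0-q|\le2^{-l}\}$ has positive measure. Almost every orbit visits $B$ infinitely often in both time directions. If $\Phi^j\x\in B$, put $Y_j=*$ and $\hat X_j=q$. Otherwise proceed inductively from the last visit to $B$. Let $c_n$ be the first term in the list of $(\omega_{j-1},\hat X_{j-1},\varrho_{j-1})$ that is within $\varrho_{j-1}/4$ of $X_j$, and put
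\[
\hat X_j:=c_n,\qquad Y_j:=(\ell_j-\ell_{j-1},\,n).
\]
Properties (a) and (b) follow.

Finally, let $P$ be the probability vector with $P(*)=e^{-c_p}$ and $P(e,n)=e^{-c_p}n^{-p}$ for $e\in\{-1,0,1\}$. The index $n$ in $Y_0$ satisfies $\log n\le\Psi(A\circ\Phi^{-1})$. The entropy bound now follows from $H(Y_0)\le-\E_\nu\log P(Y_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)}]
First let $\nu$ be ergodic. Take the code of Proposition \ref{code} with $r\equiv\epsilon$. By the chain rule, independence of the $\omega_j$, and stationarity,
\[
I(Y_0^n;\omega_0^{n-1})=\sum_{j<n}I(Y_0^n,\omega_0^{j-1};\omega_j)\ge\sum_{j<n}I(Y_{-j}^0,\omega_{-j}^{-1};\omega_0).
\]
Also
\[
H(Y_0^n\mid\F)+I(Y_0^n;\omega_0^{n-1})\le H(Y_0^n)\le(n+1)H(Y_0).
\]
Divide by $n$ and let $n\to\infty$. Since $\hat X_0$ is a function of $(Y_{-\infty}^0,\omega_{-\infty}^{-1})$, we get
\begin{equation}\label{key}
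h(Y)+I(\hat X_0,\omega_{-\infty}^{-1};\omega_0)\le H(Y_0)\le p\int\Psi(A)\,d\nu+c_p.
\end{equation}

Now let $\epsilon\to0$, so that $\hat X_0\to X_0$ uniformly. By lower semicontinuity, the lower limit of the second term in \eqref{key} is at least $a_\nu(\varphi)$.

For a finite partition $\alpha$, \eqref{rel} gives $h(\alpha(X))\le h(Y)+H(\alpha(X_0)\mid\hat X_0)$. Choose compact subsets of the atoms of $\alpha$ whose union contains $X_0$ with probability $1-\delta$. These sets are at positive distance from each other. So, for small $\epsilon$, $\hat X_0$ determines $\alpha(X_0)$ with error probability at most $\delta$. Fano's inequality gives $H(\alpha(X_0)\mid\hat X_0)\to0$. Thus $\liminf h(Y)\ge h_\nu(\varphi)$, and
\begin{equation}\label{one}
h_\nu(\varphi)+a_\nu(\varphi)\le p\int\Psi(A)\,d\nu+c_p.
\end{equation}

All terms in \eqref{one} are affine under the ergodic decomposition, so it holds without ergodicity. Its proof used only that the $\omega_j$ are i.i.d.\ in a Polish space. We may therefore apply it to the time-$N$ map. By Lemmas \ref{power} and \ref{ant}(a),
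\[
N\big(h_\nu(\varphi)+a_\nu(\varphi)\big)\le p\int\Psi(A^N)\,d\nu+c_p.
\]
Divide by $N$, let $N\to\infty$ using Lemma \ref{power}, and then let $p\to1$.
\end{proof}

\begin{remark}
The same argument applies to arbitrary i.i.d.\ $C^1$ diffeomorphisms of a closed $d$-manifold with $\log^+\|\dd f^{\pm1}\|_\infty$ integrable. Take $\varrho_j\equiv\varrho$ constant. The cardinality in Lemma \ref{pack} is always at most $C(1+\|\dd f\|_\infty)^d$. For each $\x$ it is at most $e^{\Psi(A)}$ once $\varrho$ is small. Dominated convergence then gives \eqref{one}.

Apply this to the inverse maps and a Markovian measure. The anticipation becomes the Furstenberg entropy $I(X_1;\omega_0)$, and we obtain $h_\nu+I(X_1;\omega_0)\le\int\sum_i(\chi_\nu^i)^-\,d\nu$. It is noted in \cite{BRH} that a Ruelle-type bound on Furstenberg entropy was expected in the $C^1$ setting but was not in the literature.
\end{remark}

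\section{Proof of Theorem \ref{main}{\rm(b)}}\label{s4}

In this section $\nu$ is ergodic and log-integrable with $k\ge1$.

\begin{definition}
Let $\m$ be a probability measure on $\Gamma$. A \emph{disc representation} for $\m$ is a triple $(Z,\Xi,\psi)$ with the following properties:
\begin{itemize}
\item $Z$ and $\Xi$ are random variables with values in a Polish space $\mathcal Z$ and in $\R^k$;
\item $\psi:\mathcal Z\times\R^k\to\X$ is Borel, is $C^1$ in the second variable, and $X_0=\psi(Z,\Xi)$ $\m$-a.s.;
\item under $\m$, the conditional law of $\Xi$ given $Z$ has a density $g(Z,\cdot)$.
\end{itemize}
It is \emph{admissible at $\x$} if $\dd_\xi\psi(Z,\Xi)$ maps $\R^k\setminus\{0\}$ into the interior of $\mathcal C(\x)$.
\end{definition}

\begin{lemma}\label{discs}
If the noise is non-degenerate, then $\nu$ has countably many disc representations, all measurable with respect to $U:=(X_{-1},\omega_{-1})$, such that a.e.\ point is admissible for one of them.
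\end{lemma}

\begin{proof}
Let $\rho$ be the law of $X_0$. By Theorem \ref{main}(a), $I(X_{-1};\omega_{-1})\le a_\nu(\varphi)<\infty$. Hence
\begin{equation}\label{ac}
\text{the law of $U$ is absolutely continuous with respect to }\rho\otimes\mathbf p.
\end{equation}

Under (N1), it follows that $X_0=f_{\omega_{-1}}(X_{-1})$ has a density. For $\iota$ in a countable dense set of linear isometries $\R^k\to\X$, take $\Xi=\iota^*X_0$, $Z=X_0-\iota\Xi$ and $\psi(z,\xi)=z+\iota\xi$. Some $\iota(\R^k)$ is close enough to $E^u(\x)$ for admissibility.

Under (N2), fix a countable dense set of smooth paths in $\mathcal W$. For each linearly independent $k$-tuple from this set, choose a basis $e_1,\dots,e_k$ of its span that is orthonormal in the Cameron--Martin space. Put
\[
\Xi_i=\int_0^1\dot e_i\cdot d\omega_{-1},\qquad Z=\Big(X_{-1},\ \omega_{-1}-\sum_i\Xi_ie_i\Big),\qquad\psi((x,w),\xi)=f_{w+\sum\xi_ie_i}(x).
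\]
Under $\rho\otimes\mathbf p$, the vector $\Xi$ is standard Gaussian and independent of $Z$. By \eqref{ac} it has a conditional density under $\nu$.

Since $\rho(\X_0)=1$, \eqref{ac} also shows that the derivative of $w\mapsto f_w(X_{-1})$ at $\omega_{-1}$ has dense range $\nu$-a.s. So there are $k$ paths in the countable set whose images are arbitrarily close to a basis of $E^u(\x)$. The corresponding representation is admissible at $\x$.
\end{proof}

Fix $0<\kappa\le\kappa_*$, and let $Y$ be the code of Proposition \ref{code} for $r:=\kappa/Q$. Shrink $\Gamma$ so that the conclusions of that proposition and all temperedness statements hold on it, and so that $*$ occurs at some non-negative time.

\begin{proposition}\label{lower}
Let $\m$ be a probability measure on $\Gamma$, and let $U$ be a random variable with values in a Polish space. Suppose that $\m$ has countably many $U$-measurable disc representations, and that $\m$-a.e.\ point is admissible for one of them. Then
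\[
\liminf_{n\to\infty}\frac1n\Big(H_\m(Y_0^n\mid\omega_0^{n-1})+I_\m(U;\omega_0^{n-1})\Big)\ge\chi_\nu^++k\log(1-\kappa).
\]
\end{proposition}

\begin{proof}
Write $\mathbf Y=Y_0^n$ and $\mathbf W=\omega_0^{n-1}$. For a value $(\mathbf y,\mathbf w)$ of this pair, decode $(\hat X_j,\varrho_j)$ from the first occurrence of $*$ up to time $n$. Let $T(\mathbf y,\mathbf w)$ be the set of points of $\X$ whose orbit under $\mathbf w$ is within $\varrho_j$ of $\hat X_j$ at all these times. Put $T=\X$ if $*$ does not occur or if decoding fails. Then $X_0\in T(\mathbf Y,\mathbf W)$.

Enumerate by $i\ge1$ the pairs consisting of one of the representations $(Z_i,\Xi_i,\psi_i)$, with density $g_i$, and a rational ball $O_i\subset\R^k$. Define
\[
S_i(\mathbf y,\mathbf w,z):=\{\xi\in O_i:\psi_i(z,\xi)\in T(\mathbf y,\mathbf w)\},
\]
\[
F_{\mathbf y}(U,\mathbf w):=\sum_i2^{-i}\,\frac{\mathbf 1\{\Xi_i\in S_i(\mathbf y,\mathbf w,Z_i)\}}{g_i(Z_i,\Xi_i)\,\vol S_i(\mathbf y,\mathbf w,Z_i)},
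\]
with $0/0=0$. Conditioning the $i$-th term on $Z_i$ shows that $\E_\m F_{\mathbf y}(U,\mathbf w)\le1$ for each fixed $(\mathbf y,\mathbf w)$.

\begin{claim}\label{c1}
$\E_\m\log^+F_{\mathbf Y}(U,\mathbf W)\le H_\m(\mathbf Y\mid\mathbf W)+I_\m(U;\mathbf W)+\log2$.
\end{claim}

\begin{proof}
Let $P(\mathbf y\mid\mathbf w)$ be the conditional law of $\mathbf Y$ given $\mathbf W$, and put $F:=1+\sum_{\mathbf y}P(\mathbf y\mid\mathbf W)F_{\mathbf y}(U,\mathbf W)$. The integral of $F$ under the product of the laws of $U$ and $\mathbf W$ is at most $2$. By \eqref{dv}, $\E_\m\log F\le I_\m(U;\mathbf W)+\log2$. It remains to note that $\log^+F_{\mathbf Y}\le\log F-\log P(\mathbf Y\mid\mathbf W)$.
\end{proof}

\begin{claim}\label{c2}
$\liminf\frac1n\log F_{\mathbf Y}(U,\mathbf W)\ge\chi_\nu^++k\log(1-\kappa)$ holds $\m$-a.s.
\end{claim}

\begin{proof}
Fix a typical $\x$, and let $\tau\ge0$ be the first time with $Y_\tau=*$. By admissibility and continuity we can choose $i$ such that:
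\begin{itemize}
\item $\Xi_i\in O_i$, and $\psi:=\psi_i(Z_i,\cdot)$ is an $M$-disc at $\x$ on $O_i$ for some $M$;
\item $|\psi(\xi)_j-X_j|<r(\Phi^j\x)$ for all $\xi\in O_i$ and $0\le j<\tau$.
\end{itemize}
Let $n\ge\tau$. By Proposition \ref{code}(a), every $\xi\in S_i(\mathbf Y,\mathbf W,Z_i)$ satisfies the last inequality for all $0\le j\le n$. Apply Lemma \ref{cone} with $r_j=r(\Phi^j\x)$. The map $\Theta$ sends this set injectively into the ball of radius $L(\Phi^n\x)$ in $E^u(\Phi^n\x)$. Changing variables, we get
\[
\vol S_i(\mathbf Y,\mathbf W,Z_i)\le C_k\,M^kL(\Phi^n\x)^k(1-\kappa)^{-kn}J_n(\x)^{-1}.
\]
The index $i$ does not depend on $n$, and $0<g_i(Z_i,\Xi_i)<\infty$. The claim follows from the temperedness of $L$ and Theorem \ref{met}(II).
\end{proof}

The proposition follows from Claims \ref{c1} and \ref{c2} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(b)}]
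All three terms of \eqref{id} are affine, so we may assume that $\nu$ is ergodic. If $k=0$, they all vanish by part (a). Otherwise apply Proposition \ref{lower} to $\m=\nu$ and the representations of Lemma \ref{discs}. Since $U$ is $\G$-measurable, Lemma \ref{ant}(a) gives $I(U;\omega_0^{n-1})\le n\,a_\nu(\varphi)$. Together with \eqref{rel} and \eqref{window}, this yields
\[
h_\nu(\varphi)+a_\nu(\varphi)\ge\chi_\nu^++k\log(1-\kappa).
\]
Let $\kappa\to0$.
\end{proof}

\section{Proof of Theorem \ref{srb}}\label{s5}

\subsection{SRB measures are Markovian}
\begin{proof}[Proof of Theorem \ref{srb}{\rm(a)}]
If $h_\nu(\varphi)=\chi^+_\nu$, then $a_\nu(\varphi)=0$ by Theorem \ref{main}(a). So $\nu$ is Markovian by Lemma \ref{ant}(b).

Now let $\nu$ be SRB and let $\eta$ be a subordinate partition. Consider bounded functions on $\Omega\times\X$ that are uniformly Lipschitz in $x$. They are dense in $L^1(\nu)$, and their backward Birkhoff averages are constant on unstable manifolds. Hence invariant subsets of $\{k\ge1\}$ are $\eta$-measurable modulo $\nu$. So almost every ergodic component with $k\ge1$ has the same conditional measures on $\eta$ as $\nu$. Components with $k=0$ satisfy the entropy formula by Theorem \ref{main}(a). We may therefore assume that $\nu$ is ergodic with $k\ge1$.

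Fix a typical atom, with conditional measure $\m$. Cover its unstable manifold by countably many $C^1$ charts $\psi(i,\cdot):\R^k\to W^u$. Let $Z$ be the first index whose chart contains $X_0$, and let $\Xi$ be the coordinate of $X_0$ in that chart. By absolute continuity, this is a disc representation for $\m$. It is admissible $\m$-a.e.\ by Theorem \ref{met}(III).

Since $\omega$ is constant under $\m$, Proposition \ref{lower} with $U=X_0$ gives
\[
\liminf_{n\to\infty}\frac1nH_\m(Y_0^n)\ge\chi_\nu^++k\log(1-\kappa).
\]
Now $H(Y_0^n\mid\F)\ge H(Y_0^n\mid\eta)$, and the right side is the average of $H_\m(Y_0^n)$ over the atoms. Fatou's lemma, \eqref{rel} and the limit $\kappa\to0$ give $h_\nu(\varphi)\ge\chi_\nu^+$. Theorem \ref{main}(a) gives the reverse inequality.
\end{proof}

\subsection{Markovian measures are SRB}
We first show that a Markovian measure dominates an average of volumes on local unstable manifolds.

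\begin{proposition}\label{dom}
Let the noise be non-degenerate, and let $\mu$ be ergodic, Markovian and log-integrable with $k\ge1$. There are a set $K$ with $\mu(K)>0$ and constants $\delta',C>0$ such that, for every Borel $F\ge0$,
\begin{equation}\label{domeq}
\int_K\mathcal JF\,d\mu\le C\int F\,d\mu,\qquad\mathcal JF(\x):=\int_{\{u\in E^u(\x):|u|<\delta'\}}F(\omega,y^\x(u))\,du.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{discs}, some $\G$-measurable representation $(Z,\Xi,\psi)$ is admissible on a set of positive measure. Choose $M\ge1$, a compact set $\Sigma\subset\mathcal Z\times\R^k$ on which $M^{-1}\le g\le M$, and a set $K\subset\Gamma$ of positive measure such that on $K$:
\begin{itemize}
\item $L\le M$, $M_0\le M$, and $Q\circ\Phi^{-j}\le Me^{\lambda j}$ for all $j\ge0$;
\item $(Z,\Xi)\in\Sigma$, and $\psi(Z,\cdot)$ is an $M$-disc on $B(\Xi,1/M)$.
\end{itemize}
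Put $\delta=\kappa_*/(2M)$ and $\delta'=\delta/(4M^2)$. Constants $C$ below depend only on $M$, $k$, $\lambda$ and $\kappa_*$ until the last step.

By approximation in $L^1$ of the two finite measures in \eqref{domeq}, it suffices to consider $F$ with values in $[0,1]$ that is uniformly Lipschitz in $x$ and $\F_{-l}^\infty$-measurable in $\omega$ for some $l$. Let $n\ge l$ and $(Z_n,\Xi_n):=(Z,\Xi)\circ\Phi^{-n}$. For $\xi,\xi'\in\R^k$ and $0\le j\le n$, define
\[
y_{-j}(\xi):=\varphi(n-j,\theta_{-n}\omega)\psi(Z_n,\xi),
\]
\[
d_n(\xi,\xi'):=\max\Big\{e^{2\lambda n}|\xi-\xi'|,\ \max_{0\le j\le n}e^{2\lambda j}|y_{-j}(\xi)-y_{-j}(\xi')|\Big\}.
\]
Thus $y_{-j}(\Xi_n)=X_{-j}$. The metric $d_n$ depends only on $Z_n$ and $\omega_{-n}^{-1}$. Denote its open balls by $B_n(\xi,\cdot)$, and put
\[
\mathcal A_n(\xi):=\frac1{\vol B_n(\xi,2\delta)}\int_{B_n(\xi,\delta)}F(\omega,y_0(\xi'))\,d\xi'.
\]

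\begin{claim}\label{c3}
On $K\cap\Phi^nK$ we have $\mathcal JF\le C\mathcal A_n(\Xi_n)+o(1)$, uniformly as $n\to\infty$.
\end{claim}

\begin{proof}
Apply Lemma \ref{cone} at $\Phi^{-n}\x$ to the disc $\psi(Z_n,\cdot)$ on $B(\Xi_n,1/M)$, with radius $2\delta e^{-2\lambda j}$ at time $-j$. The corresponding errors are at most $\kappa_*e^{-\lambda j}$, so they are summable. Hence $\Theta(\xi)=(y_0(\xi)-X_0)^u$ is injective on the open set $S\supset B_n(\Xi_n,2\delta)$. Its Jacobian lies between $C^{-1}J$ and $CJ$, where $J=J_n(\Phi^{-n}\x)$. Since $|\Theta|\le2\delta M\le1$ on $B_n(\Xi_n,2\delta)$, we get
\begin{equation}\label{volb}
\vol B_n(\Xi_n,2\delta)\le C/J.
\end{equation}

For $\xi\in S$, Lemma \ref{cone}(a) and \eqref{norms} give
\begin{equation}\label{back}
|y_{-j}(\xi)-X_{-j}|\le2Me^{-3\lambda j}|\Theta(\xi)|,\qquad|\xi-\Xi_n|\le M^2e^{-3\lambda n}|\Theta(\xi)|.
\end{equation}
So the points of $S$ with $|\Theta|<\delta'$ lie in the set $\{d_n(\cdot,\Xi_n)\le\delta/2\}$, which is a compact subset of $S$. It follows that $\Theta(S)\cap\{|u|<\delta'\}$ is relatively closed in the ball $\{|u|<\delta'\}$. It is also open and contains $0$, so it is the whole ball. By \eqref{volb} and a change of variables,
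\[
\int_{|u|<\delta'}F(\omega,y_0(\Theta^{-1}u))\,du\le C\mathcal A_n(\Xi_n).
\]

The points $y_0(\Theta^{-1}u)$ and $y^\x(u)$ have the same $E^u$-coordinate. By \eqref{back} and Theorem \ref{met}(III), both backward orbits stay within the prescribed radii, and they are $Ce^{-3\lambda n}$-close at time $-n$. By Lemma \ref{cone}(c), the two points are $Ce^{-\lambda n}$-close. Since $F$ is Lipschitz, the claim follows.
\end{proof}

\begin{claim}\label{c4}
$\int_{\Phi^nK}\mathcal A_n(\Xi_n)\,d\mu\le M^2\int F\,d\mu+o(1)$.
\end{claim}

\begin{proof}
Since $\mu$ is Markovian, $(Z_n,\Xi_n)$ is independent of $\F_{-n}^\infty$. So, given $Z_n=z$ and $\F_{-n}^\infty$, the vector $\Xi_n$ has density $g(z,\cdot)$. Let $\Sigma_z$ be the section of $\Sigma$ at $z$, and let $\Sigma_z^n$ be its Euclidean $\delta e^{-2\lambda n}$-neighbourhood.

If $\xi\in B_n(\xi',\delta)$, then $B_n(\xi',\delta)\subset B_n(\xi,2\delta)$. Therefore
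\[
\int_{B_n(\xi',\delta)}\frac{d\xi}{\vol B_n(\xi,2\delta)}\le1.
\]
By Fubini's theorem and the bounds on $g$,
\begin{align*}
\int_{\Sigma_z}\mathcal A_n(\xi)g(z,\xi)\,d\xi&\le M\int_{\Sigma_z^n}F(\omega,y_0(\xi'))\,d\xi'\\
&\le M^2\int F(\omega,y_0(\xi'))g(z,\xi')\,d\xi'+M\vol(\Sigma^n_z\setminus\Sigma_z).
\end{align*}
Take expectations. The first term gives $M^2\int F\,d\mu$. The second tends to zero by dominated convergence, because $\Sigma$ is compact and the law of $Z_n$ does not depend on $n$.
\end{proof}

The two claims give $\int_{K\cap\Phi^nK}\mathcal JF\,d\mu\le C\int F\,d\mu+o(1)$. By ergodicity, the Ces\`aro averages of the left side converge to $\mu(K)\int_K\mathcal JF\,d\mu$. This proves \eqref{domeq}.
\end{proof}

Call a Borel set $N\subset\Omega\times\X$ \emph{leafwise null} for $\mu$ if, for $\mu$-a.e.\ $\x$, it meets $\{\omega\}\times W^u(\x)$ in a set of zero volume.

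\begin{cor}\label{null}
In the setting of Proposition \ref{dom}, every leafwise null set has $\mu$-measure zero.
\end{cor}

\begin{proof}
Suppose that $N$ is leafwise null and $\mu(N)>0$. The set $N^*=\bigcup_{j\ge0}\Phi^jN$ is again leafwise null, and it has full measure by ergodicity. Take $F=1-\mathbf 1_{N^*}$ in \eqref{domeq}. The right side vanishes. The projection to $E^u(\x)$ is Lipschitz, so $F(\omega,y^\x(u))=1$ for a.e.\ $u$. The left side is thus positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{srb}{\rm(b)}]
The entropy formula follows from \eqref{id} and Lemma \ref{ant}(b).

Let $\eta$ be a subordinate partition. Restrict to a Borel set of full measure in $\{k\ge1\}$ on which $W^u(\x)$ is a $k$-dimensional manifold and the subordination properties hold. Let $N$ be the set of its points with
\[
\limsup_{t\to0}t^{-k}\,\nu^\eta_\x\big(\{\omega\}\times B(x,t)\big)=\infty.
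\]
We use two facts about a finite measure on a metric space \cite[2.10.19]{Fe}. The set where its upper $k$-density is infinite has zero $k$-dimensional Hausdorff measure. Off this set, the measure is absolutely continuous with respect to Hausdorff measure.

An unstable manifold contains only countably many atoms with non-empty interior. So, by the first fact, $N$ is leafwise null for almost every ergodic component with $k\ge1$. These components are Markovian by Lemma \ref{ant}. Corollary \ref{null} now gives $\nu(N)=0$. By the second fact, the measures $\nu_\x^\eta$ are absolutely continuous.
\end{proof}

\section{SRB measures for diffusions and for the Navier--Stokes equation}\label{s6}

\begin{proof}[Proof of Corollary \ref{corsde}]
Equation \eqref{sde} generates an RDS of injective $C^2$ local diffeomorphisms. By \cite[Proposition 2.1]{LZ} and the discussion following it, there is a compact random attractor $\mathfrak A$ that carries every invariant measure, and
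\[
\E\log^+\sup_{\operatorname{dist}(y,\mathfrak A(\omega))\le1}\big(\|\dd_yf_{\omega_0}\|+\|\dd^2_yf_{\omega_0}\|\big)<\infty.
\]
These facts are stated there under (H1)--(H3), but their proofs use only (H1) and (H2). So every invariant measure is log-integrable. The parabolic H\"ormander condition implies (N1) by \cite{Ho}. Now apply Theorems \ref{main} and \ref{srb}.
\end{proof}

We write \eqref{nse} in the usual form
\begin{equation}\label{abs}
du+(\mathsf Lu+\mathsf B(u,u))\,dt=\sum_{i=1}^mq_i\,dW^i,
\end{equation}
where $\mathsf L$ is $\varepsilon$ times the Stokes operator. Its eigenvalues satisfy $\lambda_j\ge cj$. With $\|u\|:=|\mathsf L^{1/2}u|$, Ladyzhenskaya's inequality gives
\begin{equation}\label{B}
\langle\mathsf B(u,u),u\rangle=0,\qquad|\langle\mathsf B(u,v),w\rangle|\le C\big(|u|\,\|u\|\,|v|\,\|v\|\big)^{1/2}\|w\|.
\end{equation}
The following facts are classical \cite{CF,KS}. The equation can be solved pathwise. The map $(w,x)\mapsto f_w(x)$ is smooth on $\mathcal W\times\X$ and takes values in $H^1$. The derivative in $x$ is compact. By backward uniqueness, $f_w$ and its derivative are injective. So the standing assumptions hold.

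\begin{proposition}\label{nsint}
Every invariant measure $\nu$ of \eqref{abs} is log-integrable.
\end{proposition}

\begin{proof}
Let $u^y$ be the solution starting from $y$, and put $\Lambda(\x):=\sup_{|y-x|\le1}\int_0^1\|u^y\|^2\,dt$.

\begin{claim}\label{c5}
$\Lambda\in L^2(\nu)$.
\end{claim}

\begin{proof}
As in \cite{CDF}, we subtract an Ornstein--Uhlenbeck process. Let $\zeta$ be the stationary solution of $d\zeta=-\beta\zeta\,dt+dW$ in $\R^m$, where $\beta$ will be chosen large. Put $z=\sum_i\zeta^iq_i$ and $v=u-z$. By \eqref{B},
\[
\tfrac12\tfrac d{dt}|v|^2+\|v\|^2=\langle\beta z-\mathsf Lz,v\rangle+\langle\mathsf B(u,u),z\rangle.
\]
By \eqref{B} and Young's inequality, there is $C_0$ independent of $\beta$ such that
\begin{equation}\label{en}
\tfrac d{dt}|v|^2+\|v\|^2\le C_0|\zeta|^2|v|^2+C_\beta(1+|\zeta|^4).
\end{equation}

For $0<\vartheta\le\beta/2$, It\^o's formula gives
\[
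\vartheta\beta\int_0^T|\zeta|^2\,dt\le\vartheta|\zeta_0|^2+m\vartheta T+\Big(2\vartheta\int_0^T\zeta\cdot dW-2\vartheta^2\int_0^T|\zeta|^2\,dt\Big).
\]
The exponential of the bracket is a supermartingale. Hence
\begin{equation}\label{ou}
\E\exp\Big(\vartheta\beta\int_0^T|\zeta|^2\,dt\Big)\le2^{m/2}e^{m\vartheta T}.
\end{equation}
Fix $\beta$ with $\beta^2\ge16C_0$ and $mC_0/\beta\le\lambda_1/2$. For $s\le0$ put $\mathcal E_s:=\exp\int_s^0(C_0|\zeta|^2-\lambda_1)\,dt$. By \eqref{ou} with $\vartheta=8C_0/\beta$, we have $\|\mathcal E_s\|_{L^8}\le Ce^{\lambda_1s/2}$.

Apply \eqref{en} to the solution with $u(-n)=X_{-n}$. This gives
\[
|v(0)|^2\le|v(-n)|^2\mathcal E_{-n}+C_\beta\int_{-n}^0(1+|\zeta_s|^4)\mathcal E_s\,ds.
\]
The law of $v(-n)$ under $\nu$ does not depend on $n$, so the first term tends to zero in probability. The second term is bounded in $L^4$. Thus $|X_0-z(0)|^2\in L^4(\nu)$. Gronwall's lemma applied to \eqref{en} on $[0,1]$ gives
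\[
\Lambda\le C\Big(1+|X_0-z(0)|^2+\int_0^1|\zeta|^4\,dt\Big)\exp\Big(C_0\int_0^1|\zeta|^2\,dt\Big).
\]
The claim follows from \eqref{ou} and H\"older's inequality.
\end{proof}

Let $u=u^y$ with $|y-x|\le1$, and let $\mathsf Tv:=-\mathsf Lv-\mathsf B(v,u)-\mathsf B(u,v)$ be the linearised operator. Polarising the identity in \eqref{B}, we get
\begin{equation}\label{lin}
\langle\mathsf Tv,v\rangle=-\|v\|^2+\langle\mathsf B(v,v),u\rangle\le-\tfrac12\|v\|^2+C\|u\|^2|v|^2.
\end{equation}
So a first variation with unit initial value satisfies $\sup_{t\le1}|v|^2+\int_0^1\|v\|^2\,dt\le Ce^{C\Lambda}$. The second variation solves the linearised equation with zero initial value and source $-\mathsf B(v_1,v_2)-\mathsf B(v_2,v_1)$, where $v_1,v_2$ are first variations. By \eqref{B}, this source has norm at most $Ce^{C\Lambda}$ in $L^2(0,1;H^{-1})$. Hence (I1) holds with $G=Ce^{C\Lambda}$.

The logarithmic growth rate of an $i$-dimensional volume is $\sum_{j\le i}\langle\mathsf Te_j,e_j\rangle$ for some orthonormal vectors $e_j$, and $\sum_{j\le i}\|e_j\|^2\ge\sum_{j\le i}\lambda_j$; see \cite{CF}. By \eqref{lin},
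\[
\log\|\wedge^iA\|\le-ci^2+Ci\Lambda.
\]
Maximising over $i$ gives $\Psi_t(A)\le C(\Lambda+\log^+t)^2$. This is integrable by Claim \ref{c5}, so (I2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ns}]
Mattingly and Pardoux \cite[Section 3]{MP} proved the following under our assumption on $\mathcal K$. For every initial vorticity in $L^2$, almost surely the time-one Malliavin matrix $\mathcal M$ satisfies $\langle\mathcal M\phi,\phi\rangle>0$ simultaneously for all non-zero mean-zero $\phi\in L^2$.

In terms of the velocity, this says that for every $x\in\X_0:=\X\cap H^1$ and a.e.\ $w$, the derivative of $w\mapsto f_w(x)$ has dense range in $\X_0$. Its range is then dense in $\X$, so (N2) holds. By Proposition \ref{nsint}, Theorems \ref{main} and \ref{srb} apply to every invariant measure. Since $\mu$ is the only Markovian measure, the theorem follows.
\end{proof}

\begin{remark}
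The proof of Proposition \ref{nsint} applies to any finite-dimensional equation \eqref{abs} with $\mathsf L$ positive definite and $\langle\mathsf B(u,u),u\rangle=0$. Such equations do not satisfy (H2). An example is the Lorenz 96 model in dimension at least $7$, forced on two consecutive modes. For small damping, hypoellipticity, uniqueness of the stationary measure and positivity of the top exponent are established in \cite{BBP}. By Theorem \ref{srb}, this model has exactly one SRB measure.
\end{remark}

\end{document}
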